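# Water waves break down only by curvature blow-up or splash

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth irrotational drop in two or three dimensions can cease to exist in finite time only if the curvature of its surface diverges or the surface splashes. A graph-like ocean over a flat bottom can cease to exist only if the second derivatives of its elevation diverge. Nothing is assumed about the velocity, the pressure or the thickness of the fluid. This answers a question of Craig and Wayne. For rotational flows in any dimension we prove a Beale–Kato–Majda criterion whose only hypothesis on the velocity is $\int\|\omega\|_\infty\,dt<\infty$.

## 1. Introduction

We consider the free boundary Euler equations without surface tension:
$$D_tv=-\nabla p-ge_n,\quad \operatorname{div}v=0\ \text{ in }\Omega_t\subset\mathbb R^n,\qquad p=0\ \text{ on }\Gamma_t .$$
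Here $D_t=\partial_t+v\cdot\nabla$, and the free surface $\Gamma_t$ moves with the fluid. We treat two settings.

* **Drop.** $\Omega_t$ is bounded and connected, and $\Gamma_t=\partial\Omega_t$. Passing to a falling frame, we take $g=0$.
* **Ocean.** $\Omega_t=\{0<x_n<\eta(t,x')\}$, $g=1$, $v_n=0$ on the bottom, and $\eta-1$ and $v$ decay at infinity.

Write $\omega=\operatorname{curl}v$, $\nu$ for the inner unit normal, $\mathrm{II}$ for the second fundamental form, and $a=\partial_\nu p|_{\Gamma_t}$ for the Taylor coefficient. A *solution* is one given by the local theories [IPTT, WZZZ, ABZ] in $H^s$, for a fixed large integer $s$. It is defined on $[0,T)$ with $T<\infty$, and $\inf_{\Gamma_t}a>0$ for each $t<T$.

### Previous results

Craig and Wayne [CW] asked how solutions break down. They wrote that it "would be more satisfying to say that the solution fails to exist because the curvature of the surface has diverged at some point".

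The known criteria all assume control of the velocity as well.

* Christodoulou and Lindblad [CL] assume bounds on the geometry, on $\nabla v$ and on derivatives of $p$. The irrotational criteria of Wang and Zhang [WZ] and de Poyferré [dP] assume at least Lipschitz control of the surface velocity. The two-dimensional criteria in [Wu, Ag, AIT] also contain norms of the velocity.
* Wang, Zhang, Zhao and Zheng [WZZZ, Theorem 1.2] continue an ocean solution if $a$ and $\eta$ are bounded below by positive constants and
$$\sup_{t<T}\big(\|H\|_{L^2\cap L^q}+\|v\|_{W^{1,\infty}}\big)<\infty\quad\text{for some }q>2(n-1),\tag{1.1}$$
where $H$ is the mean curvature.
* Ginsberg [Gi] uses the vorticity in the interior, but retains $\nabla v$ and $\partial_\nu D_tp$ on $\Gamma_t$.
* The strongest general result is due to Ifrim, Pineau, Tataru and Taylor [IPTT, Theorem 1.7]. A drop continues if $\inf a>0$, if $\Gamma_t$ is a single graph in each ball of a fixed radius centred on it, and if
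$$\sup_{t<T}\big(\|v\|_{C^{1/2+\epsilon}}+\|\Gamma_t\|_{C^{1,\epsilon}}\big)+\int_0^T\big(\|v\|_{W^{1,\infty}}+\|\Gamma_t\|_{C^{1,1/2}}\big)dt<\infty.\tag{1.2}$$

These criteria leave open that the curvature stays bounded while the velocity becomes singular, the Taylor coefficient degenerates, or a neck of fluid pinches off. The exclusion of vanishing depth in [GG] also assumes a regular velocity.

### Results

At $x\in\partial\Omega$ take Euclidean coordinates $y=(y',y_n)$ with origin $x$ and last axis $\nu(x)$. The boundary has *sheets of radius* $r_0\le1$ if, for every $x$, it contains a graph
$$\Sigma_x=\{z(y')=(y',f(y')):|y'|<r_0\},\qquad f(0)=0,\quad|\nabla f|\le\tfrac1{10}.$$
Put $G_\alpha=1+\sup_x[\nabla f]_{C^\alpha}$. We call $\Omega$ *$\alpha$-regular*, with constants $r_0,K$, if $G_\alpha\le K$ and every collar $\{|y'|<r_0,\ 0<y_n-f(y')<r_0\}$ lies in $\Omega$. Nothing is required on the vacuum side. A solution is *uniformly $\alpha$-regular* if the constants are independent of $t<T$. For an ocean we take this to mean that $\|\eta\|_{C^{1,\alpha}}$ and $1/\eta$ are bounded.

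A drop *ends in a splash* if it is uniformly $\epsilon$-regular for some $\epsilon>0$, $\int_0^T\|\nabla v\|_\infty dt<\infty$, and two distinct surface particles have the same limit as $t\to T$.

**Theorem A (water waves).** *Let $n\in\{2,3\}$ and $\omega=0$, and suppose that the solution cannot be continued past $T$.*

1. *For a drop, either $\limsup_{t\to T}\|\mathrm{II}\|_{L^\infty(\Gamma_t)}=\infty$ or the drop ends in a splash.*
2. *For an ocean, $\limsup_{t\to T}\|\nabla^2\eta\|_\infty=\infty$.*

Both alternatives in (1) occur. See [CCFGG, CS] for splashes, and Rayleigh's collapsing cavity or [LY] for curvature blow-up.

**Theorem B (Beale–Kato–Majda criterion).** *Let $n\ge2$. Suppose the solution is uniformly $\alpha$-regular with $\frac12<\alpha<1$, and $\int_0^T\|\omega\|_\infty dt<\infty$. Then*
$$\sup_{t<T}\|v\|_{C^{1,\alpha-1/2}(\Omega_t)}<\infty .$$
*If also $\inf a>0$, then a drop continues past $T$ or ends in a splash, and an ocean continues provided $H$ is bounded as in (1.1). When $\omega=0$, the hypotheses on $a$ and $H$ are unnecessary.*

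**Theorem C (rough surfaces).** *Let $n\ge2$ and $0<\epsilon\le\frac12$. Suppose the solution is uniformly $\epsilon$-regular and $\omega$ is bounded; the latter is automatic if $n=2$ or $\omega=0$. Then $\|a\|_\infty$ and $\|v\|_{C^\sigma}$ are bounded on $[0,T)$ for every $\sigma<\frac12+\epsilon$.*

*If moreover $\int_0^TG_\alpha\,dt<\infty$ for some $\alpha>\frac12$, then $\int_0^T\|\nabla v\|_\infty dt<\infty$. In that case a drop with $\inf a>0$, or with $\omega=0$, continues past $T$ or ends in a splash.*

Since $G_{(1+\epsilon)/2}\le C(G_\epsilon G_1)^{1/2}$, the integral hypothesis holds if $\int_0^T\|\mathrm{II}\|_\infty^{1/2}dt<\infty$. Theorem C removes both velocity terms from (1.2), at the price of missing the endpoint $\alpha=\frac12$.

The starting point is Landau's inequality $\|\dot Z\|_\infty^2\le C\|Z\|_\infty\|\ddot Z\|_\infty$, adapted to the normal component of the second difference of three surface particles. The geometry controls $Z$ and the pressure controls $\ddot Z$. The resulting bound on $\dot Z$ replaces the condition $v\cdot\nu=0$ in the fixed-domain theory [BKM, F]. For Theorem A we must also rule out pinch-off. This uses a Riccati equation for the surface strain.

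## 2. Conventions

Constants $C,c>0$ may depend on the exponents, the bounds in the hypotheses, $T$, and the solution on $[0,T/2]$. They never depend on $t$. Thus estimates need only be proved for $t\ge T/2$. Conservation of energy bounds $\|v\|_2$ and, for an ocean, $\|\eta-1\|_2$. We write $d$ for the distance to $\partial\Omega$.

Hölder norms in $\Omega$ refer to the geodesic distance of $\overline\Omega$. In a regular domain, geodesic balls of radius $r\le r_0$ have volume comparable to $r^n$. Hence the usual interpolation inequalities hold uniformly, and a drop has bounded diameter. Also, the part of $\Omega$ in a Euclidean unit ball is covered by boundedly many collars and interior balls.

Since $\partial\Omega$ is embedded,
$$\Sigma_x\cap B(x,r_0)\ \text{ is open and closed in }\ \partial\Omega\cap B(x,r_0).\tag{2.1}$$

Let $\delta_h^2\psi(y')=\psi(y'+h)+\psi(y'-h)-2\psi(y')$. Define
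$$\operatorname{osc}(u,r)=\sup\{|u(\bar x)-u(x)|:x\in\Gamma,\ \bar x\in\Sigma_x,\ |\bar x-x|\le r\},$$
$$\mathcal N(r)=\sup\big|\nu(z(y'))\cdot\delta_h^2(v\circ z)(y')\big|,\qquad N_\sigma=\sup_{r\le r_0/10}r^{-\sigma}\mathcal N(r).$$
The supremum in $\mathcal N$ is over all sheets, $|y'|\le r_0/2$ and $|h|\le r$. The flat bottom contributes zero to it.

## 3. The three-particle inequality

**Lemma 1.** *Suppose the surface has sheets of radius $r_0$ during $[s,t]$. Let $\tau=t-s$, $0<\alpha\le1$ and $r\le r_0/10$. If $\tau\operatorname{osc}(v,4r)\le r$ throughout $[s,t]$, then*
$$\mathcal N(t,r)\le C\left[\big(G_\alpha(s)+G_\alpha(t)\big)\frac{r^{1+\alpha}}\tau+\int_s^t\operatorname{osc}(\nabla p,4r)+\frac{\operatorname{osc}(v(t),4r)}r\int_s^t\operatorname{osc}(v,4r)\right].$$

*Proof.* Put $G=G_\alpha(s)+G_\alpha(t)$ and $\lambda=r^{-1}\int_s^t\operatorname{osc}(v,4r)\le1$. Take $x=z(y')$ and $x_\pm=z(y'\pm h)$ as in the definition of $\mathcal N(t,r)$. Let $\Sigma$ be the part of $\Sigma_x$ above the disc of radius $2r$. By (2.1), it contains $x_\pm$.

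Let $X,X_\pm,Y$ be the trajectories through $x,x_\pm$ and an arbitrary point of $\Sigma$ at time $t$. Follow the connected set $\Sigma$ backwards. As long as it stays within $4r$ of $X$, it lies on the sheet of $X$ by (2.1), so $Y-X$ changes by at most $\lambda r$. By continuity this holds on all of $[s,t]$. If $\nu_s,\nu_t$ are the normals at $X(s),X(t)$, we obtain
$$|(Y-X)(s)-(Y-X)(t)|\le\lambda r,\qquad|\nu_s\cdot(Y-X)(s)|\le CGr^{1+\alpha}.\tag{3.1}$$

For a unit vector $e\perp\nu_t$, choose $Y(t)=x+re+O(Gr^{1+\alpha})$. Then (3.1) gives $|\nu_s\cdot e|\le\lambda+CGr^\alpha$. Therefore
$$\min_\pm|\nu_t\pm\nu_s|\le C(\lambda+Gr^\alpha).\tag{3.2}$$

Set $Z=X_++X_--2X$. Both $|Z(t)|$ and $|\nu_s\cdot Z(s)|$ are at most $CGr^{1+\alpha}$. Gravity cancels in $\ddot Z$, so $|\ddot Z|\le2\operatorname{osc}(\nabla p,4r)$. Taylor's formula gives
$$|\nu_s\cdot\dot Z(t)|\le CGr^{1+\alpha}/\tau+2\int_s^t\operatorname{osc}(\nabla p,4r).$$
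Now replace $\nu_s$ by $\nu_t$, using (3.2) and $|\dot Z(t)|\le2\operatorname{osc}(v(t),4r)\le2r/\tau$. ∎

## 4. Estimates at a fixed time

In this section $\Omega$ is $\epsilon$-regular and $\operatorname{div}v=0$.

**Lemma 2 (pressure).** *Let $\epsilon\le\alpha<1$ and $2n/(1-\alpha)\le q\le\infty$. Put $V_\alpha=1+\|v\|_{C^{(1+\alpha)/2}}+\|\omega\|_q$. Then*
$$\|\nabla p\|_{L^\infty(\Gamma)}\le CV_\epsilon^2,\qquad\operatorname{osc}(\nabla p,r)\le Cr^\alpha(G_\alpha V_\epsilon^2+V_\alpha^2).$$

*Proof.* If $B_{2s}\subset\Omega$, apply the $L^2$ div–curl identity to a cutoff of $v$ minus a constant. This gives
$$\int_{B_s}|\nabla v|^2\le C\int_{B_{2s}}|\omega|^2+CV_\alpha^2s^{n-1+\alpha}.$$
Summing over Whitney balls, we get for every Euclidean ball of radius $r\le1$
$$\int_{\Omega\cap B_r}|\nabla v|^2\le CV_\alpha^2r^{n-1+\alpha}.\tag{4.1}$$
Here we used $\int_{\Omega\cap B_r}d^{\alpha-1}\le Cr^{n-1+\alpha}$, and Hölder's inequality for $\omega$.

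We have $|\Delta p|\le|\nabla v|^2$. For a drop, compare $|p|$ with the Green potential of $|\nabla v|^21_\Omega$ in a ball containing $\Omega$. By (4.1) with $\epsilon$ in place of $\alpha$, this gives $\|p\|_\infty\le CV_\epsilon^2$. For an ocean, reflect $p$ evenly across the bottom, which adds the source $2\delta_{\{x_n=0\}}$. The exponentially decaying Green function of a slab gives the same bound.

Fix $x\in\Gamma$, and let $\Pi$ be the Newton potential of the restriction of $\Delta p$ to the collar at $x$. Summing the kernel bounds over dyadic annuli and using (4.1) gives $[\nabla\Pi]_{C^\alpha}\le CV_\alpha^2$. Subtract from $\Pi$ its affine Taylor polynomial at $x$.

Let $Q_\rho$ be the part of the collar within $\rho$ of $x$. Apply the boundary Schauder estimate [GT, Corollary 8.36], rescaled, to the harmonic function $p-\Pi$. If $\rho\le r_0/2$ and $G_\alpha\rho^\alpha\le1$, it gives
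$$\rho\|\nabla p\|_{L^\infty(Q_{\rho/2})}+\rho^{1+\alpha}[\nabla p]_{C^\alpha(Q_{\rho/2})}\le C\|p\|_{L^\infty(Q_\rho)}+C\rho^{1+\alpha}V_\alpha^2.$$
With $\epsilon$ in place of $\alpha$ and $\rho$ fixed, this shows $|\nabla p|\le CV_\epsilon^2$ near $\Gamma$. Hence $|p|\le C\rho V_\epsilon^2$ on $Q_\rho$. Taking $\rho=cG_\alpha^{-1/\alpha}$ proves the oscillation bound for $r<\rho/2$. For larger $r$ it follows from the bound on $|\nabla p|$. ∎

**Lemma 3.** *Let $0<\sigma<\min(\sigma',1-n/q)$. For every $\kappa>0$,*
$$\|v\|_{C^\sigma}\le\kappa\big(N_{\sigma'}+\|\omega\|_q\big)+C_\kappa\|v\|_2.$$

*Proof.* We use L. Simon's blow-up method. Suppose the claim fails. Then there are fields $v_k$, on domains with the same constants, such that $\|v_k\|_{C^\sigma}=1$, $\|v_k\|_2\to0$, and $N_{\sigma'}(v_k)+\|\omega_k\|_q$ is bounded.

By interpolation, $\|v_k\|_\infty\to0$. So there are points $x_k,\bar x_k$ at geodesic distance $r_k\to0$ with $|v_k(x_k)-v_k(\bar x_k)|\ge r_k^\sigma/2$. Restrict $v_k$ to a collar or interior ball around $x_k$, and consider
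$$r_k^{-\sigma}\big(v_k(x_k+r_k\,\cdot)-v_k(x_k)\big).$$
A subsequence converges locally uniformly to a nonconstant field $u$, on $\mathbb R^n$ or a half-space, with $[u]_{C^\sigma}\le1$. It is divergence free. It is curl free because $\sigma<1-n/q$.

In the half-space case, the second differences of the normal component vanish on the boundary, because $\sigma<\sigma'$. That trace is affine and sublinear, hence constant. Subtract this constant and reflect $u$. In both cases we obtain a nonconstant entire harmonic field of sublinear growth, which is impossible. ∎

**Lemma 4 (div–curl estimates).** *Let $0<\gamma\le\epsilon\le\frac12$ and $b=N_{1+\gamma}+\|v\|_{C^{1-\epsilon}}+\|v\|_2$. For all $L\ge1$ and all sufficiently large $q<\infty$,*
$$\|\nabla v\|_{C^\gamma}\le C(\|\omega\|_{C^\gamma}+b),\tag{4.2}$$
$$\|\nabla v\|_\infty\le CL(\|\omega\|_\infty+b)+Ce^{-L}\|\nabla v\|_{C^\gamma},\tag{4.3}$$
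$$\|\nabla v\|_q\le C_q(\|\omega\|_q+b).\tag{4.4}$$
*The constants depend only on $n,r_0,K$ and the exponents.*

*Proof.* **The half-space.** Let $u$ be a field on $\{y_n\ge0\}$ supported in the unit ball. Put $F=(\operatorname{div}u,\operatorname{curl}u)$, $\psi=u_n|_{y_n=0}$, and
$$\mathcal D(r)=\sup_{|y-\bar y|\le r}|F(y)-F(\bar y)|+r^{-1}\sup_{|h|\le r}\|\delta_h^2\psi\|_\infty .$$
We use the classical estimates
$$\|\nabla u\|_{C^\gamma}\le C\sup_{r\le1}\frac{\mathcal D(r)}{r^\gamma},\qquad\|\nabla u\|_\infty\le C\int_0^1\mathcal D(r)\frac{dr}r,\tag{4.5}$$
$$\|\nabla u\|_q^q\le C\Big(\|F\|_q^q+\|\psi\|_q^q+\int_{|h|\le1}\frac{\|\delta_h^2\psi\|_q^q}{|h|^{n+q-2}}\,dh\Big).\tag{4.6}$$

To obtain them, extend the tangential components of $u$ evenly and $u_n$ oddly. The Biot–Savart law writes $u$ as the field of the reflected $F$ plus the gradient of the single layer potential of $2\psi$. The first part obeys the Hölder, Dini and $L^q$ estimates for Newton potentials in a half-space. The gradient of the second part is the Poisson extension of multipliers of order one applied to $\psi$. Its three norms are therefore bounded by those of $\psi$ in $B^{1+\gamma}_{\infty,\infty}$, $B^1_{\infty,1}$ and $B^{1-1/q}_{q,q}$, which are characterized by second differences. See [GT, Chapters 4 and 9] and [St, Chapter V].

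**Localization.** Fix $x\in\partial\Omega$ and $\rho\le r_0/10$, and put $\kappa=\rho^\epsilon$. On the half-ball $B_3^+$ define
$$\Phi(y)=(\rho y',\rho y_n+f(\rho y')),\qquad\tilde v=\rho^{-1}(v\circ\Phi-v(x)).$$
Let $u=\chi\tilde v$, where $\chi\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. We have
$$\|(\nabla f)(\rho\,\cdot)\|_{C^\gamma}\le C\kappa,\qquad\|\tilde v\|_{C^{1/2}}\le Cb/\kappa.$$
Writing $*$ for bilinear expressions with constant coefficients,
$$F=\chi\,(0,\omega\circ\Phi)+\chi\,(\nabla f)(\rho\,\cdot)*\nabla\tilde v+\nabla\chi*\tilde v.$$
Since $\nu$ is parallel to $(-\nabla f,1)$, on the flat boundary we have
$$|\delta_h^2\tilde v_n|\le2|\nu\cdot\delta_h^2\tilde v|+C\kappa|\delta_h^2\tilde v|,\qquad|\nu\cdot\delta_h^2\tilde v|\le b|h|^{1+\gamma}.\tag{4.7}$$
The discrete Leibniz rule gives $|\delta_h^2\psi-\chi\delta_h^2\tilde v_n|\le C|h|^{3/2}\|\tilde v\|_{C^{1/2}}$.

With $Y=\|\nabla v\|_\infty+\rho^\gamma[\nabla v]_{C^\gamma}$, these bounds give
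$$\mathcal D(r)\le C\min\big\{\|\omega\|_\infty+\kappa\|\nabla v\|_\infty,\ r^\gamma(\|\omega\|_{C^\gamma}+\kappa Y)\big\}+Cr^\gamma b/\kappa .$$
Here $C$ is independent of $\rho$. Interior balls of radius comparable to $\rho$ are treated in the same way, without boundary terms.

The first estimate in (4.5) now gives $Y\le C(\|\omega\|_{C^\gamma}+\kappa Y+b/\kappa)$. A small fixed $\kappa$ proves (4.2). In the second estimate, split the integral at $r^\gamma=e^{-L}$:
$$\|\nabla v\|_\infty\le CL(\|\omega\|_\infty+\kappa\|\nabla v\|_\infty)+Ce^{-L}\|\nabla v\|_{C^\gamma}+Cb/\kappa.$$
Taking $\kappa=c/L$ proves (4.3).

**The $L^q$ estimate.** Put $Q=\Phi(B_3^+)$, $Q'=\Phi(B_{1/2}^+)$, $m_Q=\|v\|_{L^\infty(Q)}\le b$, and $\vartheta=\gamma/(1+\gamma)$. In (4.7),
$$|\nu\cdot\delta_h^2\tilde v|\le C_\rho\min(b|h|^{1+\gamma},m_Q)\le C_\rho|h|\,b^{1-\vartheta}m_Q^\vartheta.$$
The cutoff errors in $F$ and in $\delta_h^2\psi$ are at most $C_\rho m_Q$ and $C_\rho|h|m_Q$, respectively. The trace theorem handles the term $\kappa|\delta_h^2\tilde v|$. Thus (4.6) gives
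$$\|\nabla v\|_{L^q(Q')}\le C\|\omega\|_{L^q(Q)}+C\kappa\|\nabla v\|_{L^q(Q)}+C_\rho b^{1-\vartheta}m_Q^\vartheta .$$

Interpolation between $L^2$ and $C^{1/2}$ gives $m_Q^{n+1}\le C_\rho b^n\|v\|_{L^2(Q)}$. Sum $q$-th powers over a cover whose overlap is bounded independently of $\rho$. If $q\vartheta\ge2(n+1)$, the last terms sum to at most $C_\rho b^q$. A small fixed $\kappa$ proves (4.4). ∎

## 5. The bounds in Theorems B and C

**Proposition 5.** *Let the solution be uniformly $\alpha$-regular, $0<\alpha<1$, and let $2n/(1-\alpha)<q\le\infty$. Then*
$$N_{\alpha+1/2}(t)+\|v(t)\|_{C^{(1+\alpha)/2}}\le C\Big(1+\sup_{s\le t}\|\omega(s)\|_q\Big).$$

*Proof.* Let $V=\sup_{s\le t}V_\alpha(s)$. On $[0,t]$ we have $\operatorname{osc}(v,4r)\le CVr^{(1+\alpha)/2}$. Lemma 2 gives $\operatorname{osc}(\nabla p,4r)\le CV^2r^\alpha$.

Apply Lemma 1 with $\tau=cr^{1/2}/V$. Each of its three terms is at most $CVr^{\alpha+1/2}$. Hence $N_{\alpha+1/2}\le CV$ on $[0,t]$. Since $(1+\alpha)/2<\alpha+\frac12$, Lemma 3 gives
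$$V\le C\kappa V+C_\kappa\Big(1+\sup_{s\le t}\|\omega\|_q\Big).$$
Take $\kappa$ small. ∎

**Lemma 6.** *Let the solution be uniformly $\epsilon$-regular, and let $\gamma,b$ be as in Lemma 4. If $\int_0^T(1+\|\omega\|_\infty)(1+b)\,dt<\infty$, then $\|\nabla v(t)\|_{C^\gamma}\le C(1+b(t))$.*

*Proof.* This is the argument of [BKM] in Hölder norms. Let $W=e+\|\omega\|_{C^\gamma}$. Geodesic distances between particles change at relative rate at most $\|\nabla v\|_\infty$, and $D_t\omega=\omega*\nabla v$. Therefore
$$W(t)\le W(0)+C\int_0^t\big(\|\nabla v\|_\infty W+\|\omega\|_\infty\|\nabla v\|_{C^\gamma}\big).$$
By (4.2), and by (4.3) with $L=\log W$, the integrand is at most
$$C(1+\|\omega\|_\infty)(1+b)\,W\log W.$$
So $W$ is bounded, and (4.2) finishes the proof. ∎

**The bound in Theorem B.** Take $\epsilon=\frac12$, $\gamma=\alpha-\frac12$, and $q$ large. Proposition 5 gives $b(t)\le C(1+\sup_{s\le t}\|\omega\|_q)$. By (4.4),
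$$\frac d{dt}\|\omega\|_q\le C\|\omega\|_\infty\|\nabla v\|_q\le C\|\omega\|_\infty\Big(1+\sup_{s\le t}\|\omega\|_q\Big).$$
Gronwall's inequality bounds $\|\omega\|_q$, and hence $b$. Now apply Lemma 6. ∎

**The bounds in Theorem C.** Proposition 5 with $q=\infty$ bounds $N_{1/2+\epsilon}$ and $V_\epsilon$. Lemmas 2 and 3 then give the first assertion.

For the second, decrease $\alpha$ so that $\frac12<\alpha<\frac{1+\epsilon}2$, and fix $0<\gamma<\alpha-\frac12$. Put $\Theta=G_\alpha+V_\alpha^2$. Lemma 2 gives $\operatorname{osc}(\nabla p,4r)\le C\Theta r^\alpha$. Since $V_\epsilon$ is bounded, Lemma 1 applies for every $\tau\in[\tau_r,2\tau_r]$, where $\tau_r=cr^{1/2}$. Averaging over $\tau$ gives
$$\mathcal N(t,r)\le Cr^{\alpha+1/2}\Big(\Theta(t)+\frac1{\tau_r}\int_{t-2\tau_r}^t\Theta\Big).$$
Multiply by $r^{-1-\gamma}$, integrate in time, and sum over dyadic $r$:
$$\int_0^tN_{1+\gamma}\le C+C\int_0^t\Theta.$$

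Let $\sigma=\frac12+\alpha-\frac\epsilon2<1$. Interpolation and Lemma 3 give
$$V_\alpha^2\le C+CV_\epsilon\|v\|_{C^\sigma}\le\kappa N_{1+\gamma}+C_\kappa.$$
Taking $\kappa$ small shows that $N_{1+\gamma}\in L^1(0,T)$. By Lemma 3, also $b\in L^1(0,T)$. Lemma 6 completes the proof. ∎

## 6. Bounded curvature prevents pinch-off

**Proposition 7.** *Let $n\in\{2,3\}$ and $\omega=0$. Suppose that $\mathrm{II}$ (for a drop) or $\nabla^2\eta$ (for an ocean) is bounded on $[0,T)$. Then the solution is uniformly $1$-regular.*

*Proof.* For an ocean, the energy and the hypothesis bound $\|\eta\|_{C^2}$. We reflect across the bottom, so that $\Omega=\{|x_n|<\eta\}$, $\Gamma=\partial\Omega$, $p$ is even and $v$ is harmonic. Put $P=p-(\eta-|x_n|)$. For a drop put $P=p$. In both settings:

* $|\mathrm{II}|\le K$ and $d\le d_0$, for constants $K,d_0$;
* $P=0$ on $\Gamma$ and $|\Delta P|\le|\nabla v|^2+C$ in $\Omega$;
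* $\nabla p-\nabla P$ is uniformly bounded and Lipschitz along each sheet.

The curvature bound provides sheets of a fixed radius $r_0$ with $G_1\le C$. We have to find collars. Set $\theta=1/(n+2)$ and
$$U(t)=1+\sup_{s\le t}\|v\|_\infty,\qquad M(t)=U(t)+\sup_{s\le t}\|\nabla v\|_\infty .$$

### Step 0. Nearby sheets

A nonnegative function $\varphi$ with bounded $C^2$ norm on a ball satisfies $|\nabla\varphi|^2\le C\varphi$ on the concentric half ball (Glaeser's inequality).

Let $\bar x\in\Gamma$ be close to $x\in\Gamma$. By (2.1), the function $y_n-f(y')$ vanishes either identically or nowhere on a fixed neighbourhood of $\bar x$ in $\Sigma_{\bar x}$. Its tangential gradient at $\bar x$ is therefore $O(|x-\bar x|^{1/2})$. It follows that
$$\min_\pm|\nu(\bar x)\pm\nu(x)|\le C|x-\bar x|^{1/2}\qquad(x,\bar x\in\Gamma).\tag{6.1}$$

Fix a small $r_1\ll r_0$. Suppose $|\bar x-x|\le r_1$ and $\bar x$ lies strictly above $\Sigma_x$. By (6.1), $\Sigma_{\bar x}$ contains a graph $y_n=f_+(y')>f(y')$ over $|y'|<r_0/2$, with $\|f_+\|_{C^2}\le C$. Glaeser's inequality shows that the gap $\ell=f_+-f$ satisfies
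$$\ell(y')\le C\big(\ell(\bar y')+|y'-\bar y'|^2\big)\qquad(|y'|,|\bar y'|\le r_1).\tag{6.2}$$

Let $\rho(x)$ be the largest $\rho\le r_1$ such that
$$B^+_\rho(x):=B(x,\rho)\cap\{y_n>f(y')\}\subset\Omega.$$
For all sufficiently small $c$,
$$\mathcal R_x=\{|y'|<c\sqrt{\rho(x)},\ 0<y_n-f(y')<c\rho(x)\}\subset\Omega.\tag{6.3}$$
Indeed, a point of $\Gamma$ in $\mathcal R_x$ would lie on a sheet with $\ell(0)<\rho(x)$, by (6.2). This contradicts the definition of $\rho(x)$.

### Step 1. Pressure bounds independent of the thickness

We claim that on $\Gamma$,
$$|\nabla p|\le CM^{2-2\theta},\qquad|\nabla p(x)|\le C(1+M^2\rho(x)),\qquad\operatorname{osc}(\nabla p,r)\le CM^2r^{1/2}.\tag{6.4}$$

The curvature bound gives $\Delta d\le nK$ in $\Omega$, in the sense of distributions. Given a continuous $\Psi\ge0$, define
$$\phi(0)=0,\qquad\phi'(s)=\int_s^{d_0}e^{nK(s'-s)}\Psi(s')\,ds'.$$
Then
$$-\Delta\phi(d)\ge\Psi(d),\qquad0\le\phi(d)\le Cd\int_0^{d_0}\Psi.\tag{6.5}$$
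Since $v$ is harmonic with bounded energy, $|\nabla v|^2\le Cd^{-n-2}$. Take $\Psi(s)=C\min(M^2,s^{-n-2})$. The maximum principle, which also holds for bounded functions on domains contained in a slab, gives $|P|\le CM^{2-2\theta}d$. This proves the first bound.

Next let $\rho=\rho(x)$. We show that $|P|\le CM^2\rho^2$ on $B_\rho^+(x)$. This is clear if $\rho=r_1$. Otherwise, by (2.1), some point of $\Gamma$ strictly above $\Sigma_x$ lies at distance $\rho$ from $x$. Let $f_+$ describe its sheet. On $\mathcal O=\{|y'|<r_1,\ f<y_n<f_+\}$, the function $Q=(y_n-f)(f_+-y_n)$ satisfies
$$\Delta Q=-2(1+\nabla f\cdot\nabla f_+)+O(\ell)\le-1,$$
because $r_1$ is small. The maximum principle in $\mathcal O\cap\Omega$ gives
$$|P|\le CM^2(2nQ+|y'|^2).$$
On $B^+_\rho(x)\subset\mathcal O$ this is at most $CM^2\rho^2$, by (6.2).

The rescaled boundary estimate now gives $|\nabla P|\le CM^2\rho$ and $[\nabla P]_{C^{1/2}}\le CM^2$ on $B^+_{\rho/2}(x)$. This proves the second bound in (6.4). It also proves the third for nearby points $x,\bar x$ of a sheet when $|x-\bar x|<\frac12\max(\rho(x),\rho(\bar x))$. In the remaining case, $|\nabla P|\le CM^2|x-\bar x|$ at both points.

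### Step 2. The rotation of the normal

Use (6.4) in Lemma 1, with $\alpha=1$ and $\tau=cr^{3/4}/M(t)$. This gives
$$N_{5/4}\le CM.\tag{6.6}$$

The matrix $A=\nabla v$ is symmetric and trace free. On $\Gamma$, let $S$ be its tangential block, and let $w$ be the tangential part of $A\nu$.

Fix $x\in\Gamma$ and a unit tangent vector $e$. Put $\psi(s)=\nu(x)\cdot v(z(se))$, so that $\psi'(0)=e\cdot w$. By (6.6) and the curvature bound,
$$|\psi(2s)-2\psi(s)+\psi(0)|\le CMs^{5/4}.$$
Summing the differences of dyadic difference quotients gives $|\psi'(0)|\le2U/r+CMr^{1/4}$. Choosing $r=c(U/M)^{4/5}$, we obtain
$$|w|\le CE,\qquad\text{where }E:=M^{4/5}U^{1/5}+M^{1-\theta}.\tag{6.7}$$

### Step 3. The Riccati equation

We prove that
$$M(t)\le\frac C{T-t},\qquad\int_0^TE\,dt<\infty.\tag{6.8}$$

Along a surface particle, $D_tA=-A^2-\nabla^2p$ and $D_t\nu=-w$. Transport an orthonormal tangent frame by $D_te_i=(e_i\cdot w)\nu$. Since $\nabla p=a\nu$ on $\Gamma$, in this frame
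$$D_tS=-S^2+w\otimes w-a\nabla\nu=-S^2+O(E^2),$$
by (6.4) and (6.7). As $E$ is nondecreasing, comparison gives
$$\lambda_{\max}(S)\le CE.\tag{6.9}$$

Put $m(t)=\sup_{\Gamma_t}(-\lambda_{\min}(S))$ and $m^*(t)=\max(1,\sup_{s\le t}m(s))$. These functions are locally Lipschitz. Differentiating at a maximizing particle gives $\dot m\ge m^2-CE^2$ for almost every $t$ with $m>0$.

The matrix $A$ is harmonic, and on $\Gamma$ it is determined by $S$ and $w$. Hence $M\le C(m^*+E+U)$. By Young's inequality,
$$M\le C(m^*+U),\qquad E\le\kappa m^*+C_\kappa U\quad\text{for every }\kappa>0.$$
So there is $\kappa_0>0$ such that, for almost every $t$,
$$U\le\kappa_0m^*\ \text{ and }\ m\ge m^*/2\quad\Longrightarrow\quad\dot m\ge m^2/2.\tag{6.10}$$

Also, $|v|$ attains its maximum on $\Gamma$. Thus, for almost every $t$, either $\dot U=0$ or
$$\dot U\le|\nabla p(x)|+g\quad\text{at a point }x\in\Gamma_t\text{ with }|v(x)|=U-1.\tag{6.11}$$

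*Case 1: $m^*/U$ is bounded.* Then $M\le CU$. Suppose $U\ge2$, and let $x$ be as in (6.11). If $c$ in (6.3) is small enough, then $|v|\ge U/4$ on $\mathcal R_x$. The energy bound gives
$$U^2\rho(x)^{(n+1)/2}\le C.$$
By the second estimate in (6.4),
$$\dot U\le C\big(1+U^{2-4/(n+1)}\big)\le CU.$$
This is the only place where $n\le3$ is used. Hence $U$ and $M$ are bounded, and (6.8) holds.

*Case 2: $m^*/U$ is unbounded.* For a large $\Lambda$, let $t_1$ be the first time at which $m^*=\Lambda U$. Since $U$ is nondecreasing, $m(t_1)=m^*(t_1)\ge\Lambda$.

As long as the hypotheses of (6.10) persist after $t_1$, the function $m$ increases. So $m=m^*$ and $M\le Cm$. By (6.11) and (6.4),
$$\dot U\le Cm^{2-2\theta}\le Cm^{-2\theta}\dot m,$$
and therefore
$$U\le U(t_1)+Cm^{1-2\theta}\le(\Lambda^{-1}+C\Lambda^{-2\theta})\,m\le\tfrac12\kappa_0m$$
when $\Lambda$ is large. The hypotheses of (6.10) thus persist until $T$.

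Since $m$ is finite before $T$, (6.10) forces $m\le2/(T-t)$. Moreover $U\le Cm^{1-2\theta}$, so $E\le C(T-t)^{-1+2\theta/5}$. This proves (6.8).

### Step 4. The thickness decays at most logarithmically

We use the two-point function from Andrews' noncollapsing argument [An]:
$$k(x,\bar x)=\frac{2\nu(x)\cdot(\bar x-x)}{|\bar x-x|^2},\qquad\mu(t)=\max\Big(\mu_0,\sup_{x\ne\bar x\in\Gamma_t}k(x,\bar x)\Big).$$
Every point of $\Gamma_t$ has an interior tangent ball of radius $1/\mu$.

Choose $\mu_0>K$ so large that $k\le\mu_0/2$ whenever $\bar x\in\Sigma_x$ or $|\bar x-x|\ge r_0$. On compact time intervals the remaining pairs stay in a compact set away from the diagonal. So $\mu$ is locally Lipschitz, and the supremum is attained when $\mu>\mu_0$.

At a maximizing pair, differentiation in $x$ gives $(\nabla\nu+\mu I)(\bar x-x)^\top=0$, where $\top$ denotes the tangential part. Since $\mu>K$, it follows that $\bar x-x=2\nu(x)/\mu$. The segment $[x,\bar x]$ is thus a diameter of an interior ball. Differentiating $k$ along the two particles gives, for almost every such $t$,
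$$\dot\mu=\mu\cdot\big(\text{mean of }\varphi\text{ over }[x,\bar x]\big),\qquad\varphi(\zeta)=-\nu(x)\cdot A(\zeta)\nu(x).\tag{6.12}$$

The function $\varphi$ is harmonic. On $\Gamma$ we have $-\nu\cdot A\nu=\operatorname{tr}S\le CE$, by (6.9). By (6.1), for $\zeta\in\Gamma$ and any $s>0$,
$$\varphi(\zeta)\le CE+CM|\zeta-x|^{1/2}\le CE+CM\big(s^{1/2}+s^{-3/2}|\zeta-x|^2\big).$$
Take $\phi$ from (6.5) with $\Psi=2n$. Then $|\zeta-x|^2+\phi(d(\zeta))$ is superharmonic in $\Omega$, and it is at most $C/\mu$ on $[x,\bar x]$. The maximum principle with $s=\mu^{-1/2}$ gives $\varphi\le CE+CM\mu^{-1/4}$ on this segment. By (6.12),
$$\frac d{dt}\mu^{1/4}\le CE\mu^{1/4}+CM.\tag{6.13}$$
Together with (6.8), this yields
$$\mu(t)\le C\log^4\frac{2T}{T-t}.\tag{6.14}$$

### Step 5. Conclusion

Let $\rho=c/\sup_{s\le t}\mu(s)$. Because of the interior balls, the domains $\rho^{-1}\Omega_s$, $s\le t$, are $1$-regular with constants independent of $t$ and of the small number $c$.

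Apply (4.2) to $\rho^{-1}v(s,\rho\,\cdot)$ with $\gamma=\frac14$ and $\epsilon=\frac12$. Absorb the $C^{1/2}$ norm in $b$ by interpolation, and use (6.6). Taking the supremum over $s\le t$ gives
$$M(t)\le C\rho^{1/4}M(t)+C\rho^{-1-n/2}.$$
For small $c$, it follows that $M(t)\le C\sup_{s\le t}\mu(s)^{1+n/2}$. By (6.14), $M$ is integrable on $[0,T)$. Then (6.13) shows that $\mu$ is bounded.

Uniform interior balls provide uniform collars. For an ocean they also give $\eta\ge c$. ∎

## 7. Continuation

Assume all the hypotheses of Theorem B or C that precede its continuation statement. By Section 5, there is $\epsilon>0$ such that the solution is uniformly $\epsilon$-regular and
$$\sup_{t<T}\|v\|_{C^{1/2+\epsilon}}+\int_0^T\big(\|v\|_{W^{1,\infty}}+G_{1/2}\big)dt<\infty.\tag{7.1}$$
The flow maps $X_t$ are therefore uniformly bi-Lipschitz for the geodesic distances. They converge in $C^1$ to a map $X_T$.

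**The Taylor coefficient when $\omega=0$.** Now $-\Delta p=|\nabla v|^2$, and $p\ge0$. We first show that $p\ge c$ on some interior ball of fixed radius.

For an ocean, the maximum principle applied to $p+x_n$ gives $p\ge\inf\eta-x_n$, which suffices.

For a drop, let $\bar v$ be the mean velocity. The quantity $\int|v-\bar v|^2$ is conserved, and it is positive because $a(0)>0$. Poincaré's inequality on $\Omega_0$, applied to $v\circ X_t$, gives $\int_{\Omega_t}|\nabla v|^2\ge c$. By (7.1) and harmonicity, $|\nabla v|^2\le Cd^{2\epsilon-1}$. So a fixed part of this integral comes from one ball $B_r$ with $B_{2r}\subset\Omega_t$ and $r\ge c$. Comparison with the Green potential in $B_{2r}$ gives $p\ge c$ on $B_r$.

Harnack chains in $\Omega_0$, transported by $X_t$, spread this lower bound to all points at a fixed distance from $\partial\Omega_t$. Hopf's lemma for $C^{1,\epsilon}$ domains then gives $\inf_{t<T}\inf_{\Gamma_t}a>0$.

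**Drops.** If $X_T$ is not injective on $\Gamma_0$, the drop ends in a splash.

If it is injective, there is $R>0$ such that $\Gamma_t\cap B(x,R)\subset\Sigma_x$ for all $t<T$ and $x\in\Gamma_t$. Otherwise there would be pairs of surface particles whose Euclidean distance tends to zero while their distance along the surface is at least $r_0$. Their labels would subconverge to distinct points with the same image under $X_T$.

Geodesic and Euclidean distances are now comparable, so (7.1) implies (1.2). By [IPTT, Theorem 1.7], the solution continues.

**Oceans.** Under the hypotheses on $a$ and $H$ in Theorem B, our bound on $v$ gives (1.1), and [WZZZ, Theorem 1.2] applies.

If $\omega=0$, we use [dP, Theorem 1.2] instead. Write $\mathfrak a=-\partial_np|_\Gamma$. That theorem gives continuation if $\eta$ and $\mathfrak a$ are bounded below by positive constants and
$$\|\eta\|_{C^{1,1/2}}+\|v|_\Gamma\|_{C^{1,\gamma}}+\|\mathfrak a\|_{C^{1/2}}+\|D_t\mathfrak a\|_\infty$$
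is bounded for some $\gamma>0$. Take $\gamma=\alpha-\frac12$. Since $p$ and $\Delta p$ are bounded, Schauder estimates bound $\nabla p$ in $C^\alpha(\overline{\Omega}_t)$. Only the last term remains.

With $A=\nabla v$, direct computation gives
$$\Delta D_tp=4\operatorname{div}(A\nabla p)+2\operatorname{tr}A^3,\qquad D_tp|_\Gamma=0,\qquad\partial_nD_tp|_{x_n=0}=\partial_nv\cdot\nabla p.$$
The even extension $u$ of $D_tp$ thus solves a Dirichlet problem $\Delta u=\operatorname{div}F+F_0$ in the doubled domain. Here $F,F_0$ are bounded, and $F$ is bounded in $C^\gamma$ near $\Gamma$.

Testing with $ue^{-c|x-x_0|}$ and using Poincaré's inequality in a slab bounds $u$ in $L^2(B(x_0,1))$, uniformly in $x_0$. The local boundary estimates [GT, Theorem 8.25 and Corollary 8.36] then bound $\nabla u$ on $\Gamma$. Since $D_t\nabla p=\nabla D_tp-A\nabla p$, this bounds $D_t\mathfrak a$.

This completes the proofs of Theorems B and C.

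**Proof of Theorem A.** If the relevant curvature quantity is bounded, Proposition 7 shows that the solution is uniformly $1$-regular. Apply Theorem B with $\omega=0$ and $\alpha=\frac34$. An ocean then continues past $T$, and a drop continues or ends in a splash. ∎
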